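\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title[Real surfaces without $M$--curves]{Real algebraic surfaces without $M$--curves and the second term in Harnack's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper we show that Harnack's theorem on the existence of $M$--curves does not extend to simply connected real algebraic surfaces. Let $L$ be an ample real line bundle on a surface $X$ with real points. The largest number of real components of a smooth curve in $|L^d|$ is known to agree with the Harnack--Klein bound at the leading order $d^2$ \cite{GW}. We prove that, after replacing $L$ by its square if necessary, the difference equals $\delta(X,L)\,d+o(d)$, and that $\delta(X,L)$ may be positive even if $X$ is a maximal rational surface.

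We then construct, in every even degree $m\ge 6$, smooth real surfaces in $\PP^3$ whose real part is a sphere and on which every real curve misses the Harnack--Klein bound by at least a fixed multiple of its degree. These surfaces contain no $M$--curve at all. Finally, we deform them to surfaces which do contain $M$--curves. Hence neither the existence of $M$--curves nor $\delta(X,L)$ is a deformation invariant.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The real part of a smooth real algebraic curve of genus $g$ has at most $g+1$ connected components. This is the Harnack--Klein bound, and the curves which attain it are called $M$--curves. Harnack \cite{Har} and Hilbert \cite{Hil} constructed plane $M$--curves of every degree, and such curves exist in every ample class on a toric surface with its standard real structure \cite{Mik}. To decide on which other varieties, and in which linear systems, the bound is attained is one of the basic questions of real algebraic geometry (see \cite[Section 1.1]{An}).

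Let $X$ be a smooth real projective surface with non--empty real part $\R X$, let $L$ be an ample real line bundle, and let $m_d$ be the largest number of real components of a smooth real curve in $|L^d|$. By adjunction,
\begin{equation}\label{eq:HK}
m_d\le \tfrac12 L^2\,d^2+\tfrac12 (K_X\cdot L)\,d+2 .
\end{equation}
The problem of the growth of $m_d$ was raised by Gayet and Welschinger in the last section of \cite{GW}. The first term in (\ref{eq:HK}) is always the correct one \cite[Theorem 5]{GW}. As for the second term, the main result of \cite{GW} says that the curves which come within $ad$ of the bound are exponentially rare, but it does not tell whether they exist for small $a$.

It was observed in \cite{GW} that no ample class on a product of two non--maximal curves contains an $M$--curve (see also \cite{An}, and \cite{KOS} for a local phenomenon of the same kind). There the obstruction is topological: $H^1(X;\Z/2)$ injects into the cohomology of an ample curve, and conjugation acts trivially on the mod $2$ cohomology of an $M$--curve. It disappears if $X$ is simply connected. It also disappears if $X$ is maximal, that is, if $\R X$ and $X$ have the same total mod $2$ Betti number. As far as we know, it has remained open whether, on a simply connected surface, some $|L^d|$ must contain an $M$--curve, and whether the second term in (\ref{eq:HK}) must be the correct one.

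In this paper we answer both questions in the negative. If a curve $C$ has almost the maximal number of real components, then $C\setminus\R C$ has small genus. This was combined in \cite{GW} with a theorem of de Th\'elin \cite{dT} to show that limits of such curves are weakly laminar off $\R X$. We exhibit two situations in which the complex geometry of $X$ forces the genus of $C\setminus \R C$ to grow linearly with the degree.

The second of them belongs to complex hyperbolicity. On a compact manifold without entire curves, the area of a closed holomorphic curve is bounded by a multiple of its genus (Demailly \cite{Dem}), and the area of a holomorphic disc by a multiple of its perimeter (Duval \cite{Du2}). Saleur \cite{Sal} treated bordered curves with an error proportional to the Euler characteristic. That error is too large for us, since $\R C$ may have about $d^2$ components while the area of $C$ is of order $d$. Recently Liu, Yang and You \cite{LYY} obtained, in genus zero, an inequality independent of the number of boundary components. We need, and prove, an estimate of this type in every genus.

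\smallskip

\paragraph{\textbf{Main results}}
The precise statements are collected in Section \ref{sec:statements}, and each of them is proven in its own Part.

In \textbf{Part 1. The asymptotic Harnack deficiency} we prove that, if the real part of $L$ is orientable, for instance if $L$ is a square, then
\[
m_d=\tfrac12L^2\,d^2+\bigl(\tfrac12K_X\cdot L-\delta(X,L)\bigr)\,d+o(d)
\]
for a number $\delta(X,L)\ge0$, which vanishes as soon as one $|L^k|$ contains an $M$--curve (Theorem \ref{theo:limit}).

In \textbf{Part 2. Positive deficiency on a maximal rational surface} we show that $\delta(X,L)>0$ for a suitable $L$ on a blow--up of $\PP^1\times\PP^1$ at $50$ real points (Theorem \ref{theo:rational}). This surface is both simply connected and maximal, and no $|L^d|$ contains an $M$--curve.

In \textbf{Part 3. Surfaces in $\PP^3$ without $M$--curves} we construct, for every even $m\ge6$, a surface of degree $m$ with real points which contains no $M$--curve in any class. It has $\delta(X,\mathcal O(1))>0$, and it is rigidly isotopic to a surface for which this number is zero (Theorem \ref{theo:space}).

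\smallskip

\paragraph{\textbf{Remarks and open questions}}
Our lower bounds have the optimal order in $d$, but the constants come from compactness arguments, and we do not compute $\delta(X,L)$ in any case where it is positive. We do not know whether the limit in Theorem \ref{theo:limit} exists without the orientability assumption.

Theorem \ref{theo:space} says nothing about quartics or about surfaces of odd degree. The surface of Theorem \ref{theo:rational} does contain $M$--curves in other classes, and we do not know whether a maximal surface can be free of $M$--curves altogether.

\smallskip

{\bf Notations:}
\begin{enumerate}
\item A real variety is a complex projective variety with an antiholomorphic involution $\sigma$, and its real part is the fixed set of $\sigma$. Real curves $C$ are smooth and connected unless otherwise stated;
\item The total genus of a compact oriented surface is the sum of the genera of its components;
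\item $\Delta(z,r)\subset\C$ is the open disc of center $z$ and radius $r$, and $\Delta_r=\Delta(0,r)$. An entire curve is a non--constant holomorphic map defined on $\C$;
\item For a smooth map $u$ from a Riemann surface to a K\"ahler manifold with form $\omega$ and complex structure $J$, we set, in a conformal coordinate $x+iy$,
\[
\mu_u=\tfrac12\bigl(|u_x|^2+|u_y|^2\bigr)dx\,dy,\qquad \nu_u=\mu_u-u^*\omega=\tfrac12|u_x+Ju_y|^2dx\,dy .
\]
These measures are conformally invariant, $|u^*\omega|\le\mu_u$, and $\nu_u$ vanishes where $u$ is holomorphic. The energy $E(u)$ is the total mass of $\mu_u$.
\end{enumerate}

\part{The asymptotic Harnack deficiency}

Here we introduce the number $\delta(X,L)$, state our theorems and prove the first of them.

\section{Deficiency of real curves and of linear systems}

\subsection{The genus of the non--real part of a curve}

\begin{definition}\textbf{Harnack deficiency.}
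The deficiency of a real curve $C$ of genus $g$ is $\delta(C)=g+1-b_0(\R C)$. Let $L$ be an ample real line bundle on a smooth real projective surface $X$ with $\R X\neq\emptyset$. For large $d$ we denote by $\delta_d$ the least deficiency of a smooth real curve in $|L^d|$, and we set
\[
\delta(X,L)=\liminf_{d\to\infty}\ \delta_d/d .
\]
\end{definition}

Thus $\delta_d$ is the difference between the two sides of (\ref{eq:HK}). Let $\widehat C$ be the closed oriented surface obtained by cutting $C$ along $\R C$ and attaching a disc, called a cap, to each of the $2b_0(\R C)$ boundary circles.

\begin{lemma}\label{lem:cut}\textbf{Deficiency and genus.}
The total genus of $\widehat C$, and hence of any compact subsurface of $C\setminus\R C$, is at most $\delta(C)$. If $\delta(C)\ge3$, then $\widehat C$ has a component of genus at least $2$.
\end{lemma}

\begin{proof}
We have $\chi(\widehat C)=2-2g+2b_0(\R C)=4-2\delta(C)$. Either $C\setminus\R C$ is connected, and $\widehat C$ has genus $\delta(C)-1$, or it has two components exchanged by $\sigma$, and both components of $\widehat C$ have genus $\delta(C)/2$.
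\end{proof}

\subsection{Statement of the main theorems}\label{sec:statements}

\begin{theorem}\label{theo:limit}\textbf{Existence of the second term.}
Let $X$ and $L$ be as above, and assume that the real part of $L$ is an orientable line bundle on $\R X$. Then $\delta_d/d$ converges, and
\[
\delta(X,L)=\inf\ \delta(H)/k,
\]
where the infimum is over all $k\ge1$ and all smooth real curves $H\in|L^k|$ with $\R H\neq\emptyset$.
\end{theorem}

\begin{theorem}\label{theo:rational}\textbf{A maximal rational surface with positive deficiency.}
There is a non--empty open set of configurations of $50$ points in $\R\PP^1\times\R\PP^1$ with the following property. The blow--up $X$ of $\PP^1\times\PP^1$ at these points carries an ample real line bundle $L$ with orientable real part such that, for some $c>0$,
\[
\delta(C)\ge c\,d
\]
for every $d\ge1$ and every smooth real curve $C\in|L^d|$.
\end{theorem}

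Two smooth real surfaces of degree $m$ in $\PP^3$ are rigidly isotopic if they are joined by a path of such surfaces.

\begin{theorem}\label{theo:space}\textbf{Surfaces without $M$--curves.}
For every even $m\ge6$ there exist rigidly isotopic smooth real surfaces $X,X'\subset\PP^3$ of degree $m$, whose real parts are spheres, such that:
\begin{enumerate}
\item\label{it:none} There is $c>0$ such that $\delta(C)\ge c\deg f^*\mathcal O(1)$ for every real curve $C$ and every real morphism $f:C\to X$. In particular no $M$--curve admits a non--constant real morphism to $X$, and $\delta(X,L)>0$ for every ample real $L$. The same holds for all real surfaces close to $X$;
\item\label{it:some} A plane section of $X'$ is an $M$--curve, and $\delta(X',\mathcal O(1))=0$.
\end{enumerate}
\end{theorem}

\section{Harnack's method and the existence of the limit}

We use Harnack's small perturbations \cite{Har}, which were applied to general surfaces in \cite{GW}, and we keep track of the exact loss at each step. The following Lemma is a variant of a theorem of Scheiderer \cite{Sch}.

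\begin{lemma}\label{lem:arc}\textbf{Divisors on an arc.}
Let $H$ be a real curve and $I\subset \R H$ an open arc. If $n$ is large, every real line bundle $N$ of degree $n$ on $H$ with orientable real part has a real section whose divisor consists of $n$ distinct points of $I$.
\end{lemma}

\begin{proof}
We may assume that the genus $g$ of $H$ is positive. The identity component $T$ of the real part of the Jacobian is a compact torus of dimension $g$. It consists of the classes of real divisors of degree $0$ having even degree on each component of $\R H$ \cite{GH}.

Choose disjoint open arcs $I_1,I_2\subset I$ and a point $q\in I_2$. Each arc carries a reduced non--special divisor of degree $g$, and the Abel map is a local diffeomorphism near such a divisor. Hence the classes $D-gq$, with $D$ effective of degree $g$ and supported in $I_2$, cover a non--empty open set $U\subset T$. Since $T$ is compact and connected, a finite sum $U+\dots+U$ equals $T$. So, for $n$ large, every class in $T$ has the form $D_2-(n-g)q$ with $D_2$ effective and supported in $I_2$.

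Let $D_1$ be a reduced non--special divisor of degree $g$ in $I_1$. By orientability $N$ has even degree on each component of $\R H$, and in particular $n$ is even. Therefore the class $N-D_1-(n-g)q$ lies in $T$, and $N\sim D_1+D_2$. Finally we move the points of $D_2$ slightly to make them distinct, and we compensate by moving $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:limit}]
We trivialize the real part of $L$, so that real sections become functions on $\R X$. Let $H=\{h=0\}\in|L^k|$ be smooth with $\R H\ne\emptyset$, and fix disjoint closed arcs $I_0,I_1$ on one component of $\R H$. By Lemma \ref{lem:arc} and Serre vanishing, for all $e\ge e_0$ and $i=0,1$ there is a real section $s_{e,i}$ of $L^e$ whose restriction to $H$ has only simple zeros, all in the interior of $I_i$. After adding a generic real multiple of $h$ we may assume, by Bertini's theorem, that $\{s_{e,i}=0\}$ is smooth.

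Let $C=\{s=0\}\in|L^e|$ be a smooth real curve meeting $H$ transversally, with all $n$ intersection points in the interior of $I_i$. For small real $\lambda\neq0$ set
\[
C'=\{hs+\lambda s_{e+k,1-i}=0\}\in|L^{e+k}| .
\]
This curve is smooth, because $s_{e+k,1-i}$ does not vanish at the nodes of $H\cup C$. It meets $H$ transversally, and only in the interior of $I_{1-i}$, so the step can be repeated. Moreover $s$ has no zero on a thin rectangle around $I_{1-i}$ in $\R X$ with coordinates $x\in I_{1-i}$ and $y=h$. In this rectangle $\R C'$ is a graph $y=\varphi(x)$.

Therefore, from the second step on, $\R C$ is a graph $y=\varphi(x)$ in a rectangle around $I_i$. There $hs$ equals $y(y-\varphi)$ times a nowhere vanishing function, so it has the same sign in all $n-1$ digons between the graph and $I_i$. We choose the sign of $\lambda$ so that $\lambda s_{e+k,1-i}$ has the opposite sign along $I_i$. Then each digon produces an oval of $\R C'$. The remaining arcs of the two components involved join into one more component, and all other components of $\R C$ and $\R H$ survive. Hence
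\[
b_0(\R C')=b_0(\R C)+b_0(\R H)+n-2,\qquad g(C')=g(C)+g(H)+n-1,
\]
that is, $\delta(C')=\delta(C)+\delta(H)$.

Starting from $e=e_0,\dots,e_0+k-1$ we get $\delta_d\le d\,\delta(H)/k+O(1)$. Thus $\limsup\delta_d/d$ is at most the infimum in the statement. Conversely, for large $d$ the value $\delta_d$ is attained by a curve with real points, so $\delta_d/d$ is at least this infimum.
\end{proof}

\part{Positive deficiency on a maximal rational surface}

A curve whose class is nearly proportional to the fiber of a pencil runs nearly parallel to the fibers. In this Part we show that it inherits their non--real handles. We then find a pencil with real base points in which every fiber has such handles.

\section{Real curves close to the fibers of a pencil}

Fix a closed oriented hyperbolic surface $\Sigma_2$ of genus $2$, with area form $\alpha$. We need a version with boundary of Kneser's inequality \cite{Kn}, which follows from the usual straightening argument \cite{Gro}.

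\begin{lemma}\label{lem:kneser}\textbf{Kneser's inequality with boundary.}
There is a constant $A_0$ such that, for every compact oriented surface $S$ of total genus $p$ with piecewise smooth boundary and every smooth map $\psi:S\to\Sigma_2$,
\[
\Bigl|\int_S\psi^*\alpha\Bigr|\le A_0\,(p+\ell),
\]
where $\ell$ is the length of $\psi|_{\partial S}$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. Choose a base point on each boundary circle, and deform each boundary loop, with fixed base point, to a geodesic loop. The area form of the hyperbolic plane has a primitive of norm $1$, so this changes the integral by at most $2\ell$. The contractible loops have become constant, and we fill them with constant discs. There remain $b\le\ell/\ell_0$ boundary circles, where $\ell_0$ is the systole of $\Sigma_2$.

The new surface is not a disc, since its boundary loops are not contractible. If it is a sphere, the integral is zero. Otherwise it can be cut into at most $4p+3b$ triangles so that each boundary circle is a single edge. Straightening the triangles is a homotopy relative to the boundary, and each geodesic triangle has area less than $\pi$. Hence the original integral is at most $2\ell+\pi(4p+3\ell/\ell_0)$ in absolute value.
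\end{proof}

\begin{proposition}\label{prop:fibration}\textbf{The area of a curve in a fibered surface.}
Let $X$ be a smooth real projective surface with a K\"ahler form $\omega$, and let $\varpi:X\to\PP^1$ be a real morphism whose fibers $X_t$ are reduced and irreducible with at worst nodes. Assume that, for every $t\in\PP^1$, the smooth part of $X_t\setminus\R X$ contains a compact surface of genus $2$ with one boundary circle.

Then there is a constant $A$ such that, for every real curve $C$ and every smooth map $f:C\to X$ with $f(\R C)\subset\R X$ and $f^*\omega\ge0$,
\begin{equation}\label{eq:fibration}
\int_Cf^*\omega\le A\Bigl(\delta(C)+\sqrt{E(f)\,E(\varpi\circ f)}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$, and let $T\subset X_t\setminus \R X$ be the given surface. Since $\varpi$ is a submersion along $T$, there are a small closed disc $U$ around $t$ and a smooth embedding $T\times U\to X\setminus\R X$ over $U$. Take a smooth map $T\to\Sigma_2$ of degree one which is constant near $\partial T$. Compose it with the projection $T\times U\to T$ and extend it by the same constant. We obtain a smooth map
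\[
\phi:\varpi^{-1}(U)\to\Sigma_2
\]
which has degree one on $X_t$ and is constant near $\R X\cap\varpi^{-1}(U)$.

For $U$ small, $\varpi^{-1}(U)$ retracts by deformation onto $X_t$, and $H_2(X_t;\Z)=\Z$ by irreducibility. Therefore
\[
\omega=\kappa\,\phi^*\alpha+d\beta\qquad\text{on }\varpi^{-1}(U),
\]
with a constant $\kappa>0$ and a bounded $1$--form $\beta$.

Let $z$ be a coordinate centered at $t$ in which $U=\{|z|\le2\}$. For a regular value $r\in(1,2)$ of $|z\circ\varpi\circ f|$, let $S_r\subset C$ be the preimage of $\{|z|\le r\}$, and let $\ell(r)$ be the length of $f|_{\partial S_r}$. The coarea formula and the Cauchy--Schwarz inequality give
\[
\int_1^2\ell(r)\,dr\le A_1\sqrt{E(f)\,E(\varpi\circ f)} .
\]
Here and below the constants do not depend on $C$ and $f$. Choose $r$ such that $\ell(r)$ does not exceed the right hand side. By Stokes' formula,
\[
\int_{S_r}f^*\omega\le\kappa\int_{S_r}(\phi\circ f)^*\alpha+A_2\,\ell(r).
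\]

Remove from $S_r$ a thin tubular neighborhood of $\R C$, with boundary transverse to $\partial S_r$. The map $\phi\circ f$ is constant on the removed part. So the last integral does not change, and the new boundary contributes no length in $\Sigma_2$. By Lemma \ref{lem:cut} the remaining surface has total genus at most $\delta(C)$, and Lemma \ref{lem:kneser} yields
\[
\int_{S_r}f^*\omega\le A_3\bigl(\delta(C)+\ell(r)\bigr).
\]
Finitely many of the discs $\{|z|<1\}$ cover $\PP^1$. Since $f^*\omega\ge0$, the sum of the corresponding inequalities gives (\ref{eq:fibration}).
\end{proof}

\section{Example: the hyperboloid blown up at fifty real points}

\subsection{A pencil whose members are far from maximal}

\begin{lemma}\label{lem:pencil}\textbf{The pencil.}
There is a real pencil of curves of bidegree $(5,5)$ on $\PP^1\times\PP^1$ with $50$ distinct real base points, such that the blow--up $X$ of the base points and the induced morphism $\varpi:X\to\PP^1$ satisfy the assumptions of Proposition \ref{prop:fibration}.
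\end{lemma}

\begin{proof}
Let $a,b$ be real binary forms of degree $5$ with real, simple and interlacing roots. Then $a/b:\R\PP^1\to\R\PP^1$ is an unramified covering of degree $5$. Consider the pencil
\[
a(x)\,b(y)=t\,b(x)\,a(y).
\]
Its base points are given by $a(x)=a(y)=0$ or $b(x)=b(y)=0$. They are real and distinct, and there are $50$ of them.

For real $t\ne0,\infty$, the real part of the corresponding member is non--singular and is a five--sheeted covering of the $x$--circle. So this member, and every real curve close to it, has at most $5$ real components.

For $t=0,\infty$ the real part is a grid of five vertical and five horizontal circles. It has $25$ crossings and $50$ edges, and every cycle in it has at least $4$ edges. The real part of a nearby curve is obtained by keeping or smoothing each crossing. The real components of its normalization therefore follow closed paths in the grid, and together they use each edge exactly once. Hence there are at most $12$ of them.

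Now perturb the pencil to a real Lefschetz pencil, so that each member is smooth or has a single node. The base points remain real and distinct. By compactness of $\R\PP^1$, for a small perturbation the normalization of every real member has at most $12$ real components. All members are irreducible, since the two parts of a reducible one would have intersection number at least $5$. Their geometric genus is $15$ or $16$.

If $t$ is not real, then $X_t$ is disjoint from $\R X$ and the required surface of genus $2$ clearly exists. If $t$ is real, the normalization of $X_t$ has deficiency at least $16-12=4$. Then Lemma \ref{lem:cut} provides such a surface in its non--real part, and it may be chosen to avoid the preimages of the node.
\end{proof}

\subsection{The polarization}

\begin{proof}[Proof of Theorem \ref{theo:rational}]
Let $X$ and $\varpi$ be as in Lemma \ref{lem:pencil}. Let $F$ be the class of a fiber, $H$ the class of an ample real divisor, and $\omega$ a K\"ahler form in the class $H$. We give $\PP^1$ an area form $\omega_1$ of total area $1$. With $A$ as in Proposition \ref{prop:fibration}, fix an integer $j\ge16A^2$ and let $L$ be the ample real line bundle of class $2(H+jF)$. It is a square, so its real part is orientable.

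Let us move the $50$ points slightly within $\R\PP^1\times\R\PP^1$. The bundle $L$ is a combination of the two rulings and of the exceptional curves, so it deforms with the surface, and it stays ample. An equivariant trivialization of the family identifies the new surface with $X$, equipped with a complex structure $J'$ close to the original one. If $J'$ is close enough, every $J'$--holomorphic map $f$ satisfies the pointwise inequalities
\[
\mu_f\le2f^*\omega,\qquad \mu_{\varpi\circ f}\le(\varpi\circ f)^*\omega_1+j^{-1}f^*\omega .
\]

Let $f$ be the inclusion of a smooth real curve $C\in|L^d|$, and set $n=\int_Cf^*\omega=2d(H^2+jF\cdot H)$. Then $\int_C(\varpi\circ f)^*\omega_1=2d\,F\cdot H\le n/j$. Consequently $E(f)\le2n$ and $E(\varpi\circ f)\le2n/j$, and (\ref{eq:fibration}) becomes
\[
n\le A\,\delta(C)+2An/\sqrt j\le A\,\delta(C)+n/2 .
\]
Hence $\delta(C)\ge n/(2A)\ge d/A$.
\end{proof}

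\begin{remark}\textbf{Maximality.}
The real part of $X$ is the connected sum of a torus and of $50$ projective planes. Both $X$ and $\R X$ have total mod $2$ Betti number $54$, so $X$ is maximal.
\end{remark}

\part{Surfaces in $\PP^3$ without $M$--curves}

If the real part of a surface is very small, the caps of $\widehat C$ can be mapped with very small area. In this way a real curve gives rise to an almost holomorphic closed surface of total genus at most $\delta(C)$. We first bound the degree of such surfaces near a set without entire curves, and then we construct the examples.

\section{Degree and genus near a set without entire curves}

In this Section $\omega$ is the Fubini--Study form of $\PP^N$, normalized so that lines have area $1$. We shall use Brody's lemma \cite{Bro} in the following form: any sequence of entire curves in $\PP^N$ has a subsequence which, after affine reparametrizations, converges locally uniformly to an entire curve.

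\begin{proposition}\label{prop:degree}\textbf{The degree of an almost holomorphic surface.}
Let $W\subset\PP^N$ be a compact set containing no entire curve. There is a constant $A$ such that, for every closed connected Riemann surface $\Sigma$ of genus $p$ and every smooth map $u:\Sigma\to\PP^N$ with image in $W$,
\[
\int_\Sigma u^*\omega\le A\bigl(p+\nu_u(\Sigma)\bigr).
\]
\end{proposition}

For holomorphic maps this is Demailly's inequality \cite{Dem}. For $p=0$ it follows from the results of \cite{LYY}, whose proof also rests on a rescaling argument and on an analysis of long cylinders. To reach arbitrary genus we puncture $\Sigma$ at the places where $\nu_u$ concentrates. The proof takes the next two Subsections.

\subsection{Cylinders and discs of small energy}

The integral of $\omega$ over a disc bounded by a smooth loop $\gamma$ is well defined modulo $\Z$. Let $a(\gamma)$ be its representative in $(-\frac12,\frac12]$. There is $c_0\ge1$ such that
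\begin{equation}\label{eq:action}
|a(\gamma)|\le c_0\,\mathrm{diam}(\gamma)\,\mathrm{length}(\gamma)\le c_0\,\mathrm{length}(\gamma)^2 .
\end{equation}
Indeed, a loop of small diameter bounds a cone in an affine chart, and for the other loops it suffices to note that $|a|\le\frac12$. We fix $\varepsilon>0$ such that
\[
36\,\varepsilon<\tfrac12,\qquad (3+4c_0)\,\varepsilon<1 .
\]

\begin{lemma}\label{lem:cyl}\textbf{Long cylinders.}
Let $u:[0,T]\times\R/\Z\to\PP^N$ be smooth, with $T\ge1$. If every band $[t,t+1]\times\R/\Z$ has $\mu_u$--measure at most $\varepsilon$, then $|\int u^*\omega|\le1$.
\end{lemma}

\begin{proof}
For each integer $0\le j\le T-1$ choose $t_j\in[j,j+1]$ such that the loop $\gamma_j=u(t_j,\cdot)$ has squared length at most $2\varepsilon$. By (\ref{eq:action}), $|a(\gamma_j)|\le2c_0\varepsilon$. The integral of $u^*\omega$ between $t_j$ and $t_{j+1}$ differs from $a(\gamma_{j+1})-a(\gamma_j)$ by an integer. This integer has absolute value at most $(2+4c_0)\varepsilon<1$, so it is zero. The sum over $j$ telescopes, and the two end pieces contribute at most $3\varepsilon$.
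\end{proof}

\begin{lemma}\label{lem:brody}\textbf{Brody's lemma with an error term.}
There are $R\ge2$ and $\eta>0$ such that every smooth $u:\Delta_R\to\PP^N$ with image in $W$ and $\nu_u(\Delta_R)\le\eta$ satisfies $\mu_u(\Delta_1)\le\varepsilon$.
\end{lemma}

\begin{proof}
Otherwise there are maps $u_n:\Delta_n\to W$ with $\nu_{u_n}(\Delta_n)\le1/n$ and $\mu_{u_n}(\Delta_1)>\varepsilon$. Call a disc heavy if its $\mu_{u_n}$--measure exceeds $\varepsilon$. Starting from $\Delta_1$, replace a heavy disc $\Delta(z,r)$ by a heavy disc $\Delta(z',r/2)$ with $|z'-z|\le nr/8$, as long as one exists. The centers stay in $\{|z|\le n/4\}$ and $u_n$ is smooth, so the process stops at some $\Delta(z,r)$. The maps $v_n(w)=u_n(z+rw)$ satisfy
\begin{equation}\label{eq:rescaled}
\mu_{v_n}(\Delta_1)>\varepsilon,\qquad \mu_{v_n}\bigl(\Delta(w,\tfrac12)\bigr)\le\varepsilon\quad\text{for }|w|\le n/8,
\end{equation}
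and $\nu_{v_n}$ has mass at most $1/n$.

Embed $\PP^N$ isometrically in a Euclidean space. A subsequence of $v_n$ converges weakly in $W^{1,2}_{\mathrm{loc}}$, strongly in $L^2_{\mathrm{loc}}$ and almost everywhere to a map $v:\C\to W$. Since $J(v_n)\to J(v)$ boundedly almost everywhere, $v_x+J(v)v_y=0$.

We claim that $v$ is continuous. Fix $w$ and put $m(r)=\mu_{v_n}(\Delta(w,r))$ for $r\le\frac12$ and $n\ge 8|w|$. As $m(r)<\frac12$, the integral of $v_n^*\omega$ over $\Delta(w,r)$ equals $a(\gamma)$, where $\gamma$ is the boundary loop. By (\ref{eq:action}) and the Cauchy--Schwarz inequality,
\[
m(r)\le 1/n+4\pi c_0\,r\,m'(r).
\]
So $(m(r)-1/n)\,r^{-\kappa}$ is non--decreasing for $\kappa=1/(4\pi c_0)$, and $m(r)\le1/n+\varepsilon(2r)^\kappa$. By lower semicontinuity $\mu_v(\Delta(w,r))\le\varepsilon(2r)^\kappa$, and the claim follows from Morrey's Dirichlet growth theorem \cite[Theorem 3.5.2]{Mor}. In affine charts $v$ is now a weak solution of the Cauchy--Riemann equations. Hence it is holomorphic, and it is constant by the assumption on $W$.

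By the theorems of Fubini and Fatou, there are $\rho\in(1,2)$ and a subsequence for which the loops $\gamma_n=v_n|_{\partial\Delta_\rho}$ are bounded in $W^{1,2}$ and converge to a constant in $L^2$. Their lengths are then bounded and their diameters tend to zero, so $a(\gamma_n)\to0$ by (\ref{eq:action}). The disc $\Delta_2$ is covered by $36$ discs of radius $\frac12$, whence $\mu_{v_n}(\Delta_\rho)<\frac12$. Therefore
\[
\mu_{v_n}(\Delta_\rho)=a(\gamma_n)+\nu_{v_n}(\Delta_\rho)\longrightarrow0,
\]
which contradicts (\ref{eq:rescaled}).
\end{proof}

\subsection{Choice of the punctures and the global estimate}

Set $\theta=1/50$. The core of an injective holomorphic map $\varphi:\Delta_1\to\Sigma$ is the set $\varphi(\Delta_\theta)$.

\begin{lemma}\label{lem:net}\textbf{The punctures.}
Let $\nu$ be a measure with continuous density on a closed connected Riemann surface $\Sigma$, and let $\tau>0$. There is a set $P\subset\Sigma$ with $3\le|P|\le3+\nu(\Sigma)/\tau$ such that the core of every injective holomorphic map $\Delta_1\to\Sigma\setminus P$ has measure at most $\tau$.
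\end{lemma}

\begin{proof}
Let $P_0$ consist of three points. We give $\Sigma\setminus P_0$ the metric induced by $|dz|/(1-|z|^2)$ on its universal covering $\Delta_1$. For an injective holomorphic $\varphi:\Delta_1\to\Sigma\setminus P_0$, let $s(\varphi)\le1$ be the norm of $\varphi'(0)$. Koebe's one--quarter and growth theorems, applied to a lift of $\varphi$ fixing the origin, show that
\begin{equation}\label{eq:koebe}
\varphi(\Delta_1)\supset B\bigl(\varphi(0),s(\varphi)/4\bigr),\qquad \varphi(\Delta_\theta)\subset B\bigl(\varphi(0),4\theta s(\varphi)\bigr),
\end{equation}
where $B$ denotes a metric ball.

Call $\varphi$ bad if its core has measure greater than $\tau$. Our metric dominates a smooth metric on $\Sigma$, so $s(\varphi)$ is bounded away from zero on bad maps. We choose bad maps $\varphi_1,\varphi_2,\dots$ successively. The candidates at each step are the bad maps whose core is disjoint from the previous cores, and we take one for which $s$ is less than twice its infimum over the candidates. The process ends after at most $\nu(\Sigma)/\tau$ steps. Let $P$ be the union of $P_0$ and of the points $\varphi_i(0)$.

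Let $\varphi$ be bad, and let $\varphi_i$ be the first map whose core meets that of $\varphi$. Then $s(\varphi_i)<2s(\varphi)$. By (\ref{eq:koebe}) the distance from $\varphi(0)$ to $\varphi_i(0)$ is at most $12\,\theta s(\varphi)<s(\varphi)/4$, so the image of $\varphi$ meets $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
Let $R,\eta$ be as in Lemma \ref{lem:brody}. Cover $\Delta_R$ by $q$ discs of radius $\theta/2$ centered in $\Delta_R$, and apply Lemma \ref{lem:net} to $\nu_u$ with $\tau=\eta/q$. We equip $\Sigma\setminus P$ with its complete metric of curvature $-1$, which has area $2\pi(2p-2+|P|)$.

We recall the thick--thin decomposition \cite[Chapter 4]{Bus}. The standard collars of the short geodesics and the standard cusp neighborhoods form at most $3p+2|P|$ disjoint cylinders. Each is conformally equivalent to $(t_0,t_1)\times\R/\Z$, with $t_1=\infty$ for a cusp. The circles $\{t\}\times\R/\Z$ have universally bounded length, and outside the cylinders the injectivity radius has a universal positive lower bound.

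If $t_1-t_0\ge2R+3$, we call the part $t_0+R+1\le t\le t_1-R-1$ of the cylinder a neck. A point outside the necks lies at bounded distance, in terms of $R$, from the complement of the cylinders. Hence its injectivity radius is at least some $\iota>0$ depending only on $R$.

\emph{The necks.} Flat discs of radius $\frac12$ are embedded in a cylinder, so their cores have $\nu_u$--measure at most $\tau$. Lift $u$ to the universal covering of the cylinder. A disc of radius $R$ centered over a point of the neck then has $\nu_u$--measure at most $q\tau=\eta$. By Lemma \ref{lem:brody} the concentric unit disc has $\mu_u$--measure at most $\varepsilon$, and it covers a band of length one. By Lemma \ref{lem:cyl}, and a passage to the limit in the case of a cusp, each neck contributes at most $1$ to $\int u^*\omega$.

\emph{The rest of the surface.} Let $x$ lie outside the necks, and let $\varphi:\Delta_1\to B(x,\iota)$ be a conformal isomorphism with $\varphi(0)=x$. Lemma \ref{lem:brody} applies to $w\mapsto u(\varphi(\theta w/R))$. It gives $\mu_u(B(x,\iota'))\le\varepsilon$, where $\iota'\in(0,\iota)$ depends only on $R$. By comparison of areas, a maximal $\iota'$--separated set of such points has $O(p+|P|)$ elements, and the corresponding balls cover the complement of the necks.

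Adding the two contributions we get
\[
\int_\Sigma u^*\omega\le A_1(p+|P|)\le A_2\bigl(1+p+\nu_u(\Sigma)\bigr),
\]
with constants depending only on $W$. This proves the Proposition unless $p=0$ and $\nu_u(\Sigma)\le\eta$. In that case Lemma \ref{lem:brody}, applied to the two hemispheres, gives $E(u)\le2\varepsilon<1$, so the integer $\int u^*\omega$ is zero.
\end{proof}

\subsection{Real curves with small real part}

\begin{theorem}\label{theo:small}\textbf{A linear lower bound for the deficiency.}
Let $Y\subset\PP^N$ be a compact set containing no entire curve, and let $o\in Y$ be a real point. There are a neighborhood $W$ of $Y$ in $\PP^N$, a neighborhood $V$ of $o$ and a constant $c>0$ such that
\[
\delta(C)\ge c\,\deg f^*\mathcal O(1)
\]
for every real curve $C$ and every real morphism $f:C\to\PP^N$ with $f(C)\subset W$ and $f(\R C)\subset V$.
\end{theorem}

\begin{proof}
By Brody's lemma some compact neighborhood $W$ of $Y$ contains no entire curve. Let $A$ be the constant of Proposition \ref{prop:degree}. Take real affine coordinates $x_1,\dots,x_N$ centered at $o$ in which the Fubini--Study metric is bounded by the Euclidean one. Let $V\subset W$ be the polydisc $\{|x_i|<\rho\}$, where $\rho$ will be fixed at the end.

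We may assume that $n=\deg f^*\mathcal O(1)>0$. Each function $x_i\circ f$ is constant or takes every value at most $n$ times. On $\R C$ its values lie in $(-\rho,\rho)$, so its total variation there is at most $2\rho n$. Thus $f|_{\R C}$ has Euclidean length at most $2N\rho n$, whatever the number of components of $\R C$.

We extend $f$ to a smooth map $u:\widehat C\to W$. Across each boundary circle of the cut surface, $f$ continues holomorphically to a thin collar $[0,s]\times S^1$ which is mapped into $V$. We regard this collar as the outer part of the cap. On it we set $u(t,\vartheta)=\chi(t)f(t,\vartheta)$, where $\chi$ decreases from $1$ to $0$ and is constant near the end points. On the rest of the cap we set $u=o$. On the collar
\[
|u_t|\,|u_\vartheta|\le\bigl(\sqrt N\rho\,|\chi'|+|f_t|\bigr)|f_\vartheta| .
\]
Each component of $\R C$ bounds two caps, so for small $s$ the area of $u$ on all the caps together is less than $5N^2\rho^2n$.

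Next we choose the conformal structure, by the same device as in \cite[Lemma 2.1]{LYY}. Let $g_0$ be a metric on $\widehat C$ which is conformal on the cut surface, let $g_{FS}$ be the Fubini--Study metric, and set $g_\lambda=u^*g_{FS}+\lambda g_0$ with $\lambda>0$. Since $f$ is holomorphic, $g_\lambda$ induces the original conformal structure outside the caps, and there $\nu_u=0$. Everywhere $\mu_u$ is bounded by the area form of $g_\lambda$. So, for small $\lambda$, the caps have $\mu_u$--measure at most $M=6N^2\rho^2n$. Consequently
\[
\int_{\widehat C}u^*\omega\ge n-M,\qquad \nu_u(\widehat C)\le2M .
\]

We apply Proposition \ref{prop:degree} to the components of $\widehat C$. By Lemma \ref{lem:cut} we obtain $n-M\le A(\delta(C)+2M)$. If $\rho$ is so small that $6N^2\rho^2(1+2A)\le\frac12$, this gives $n\le2A\,\delta(C)$.
\end{proof}

\begin{remark}\textbf{The case of $M$--curves.}
The weaker conclusion that $\delta(C)\neq0$ for non--constant $f$ also follows from the above length estimate and \cite[Theorem B]{LYY}, because the two halves of an $M$--curve have genus zero.
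\end{remark}

\section{Construction of the surfaces}

From now on $m\ge6$ is even. For a real point $o\in\PP^3$, let $\mathcal P$ be the set of real forms of degree $m$ which are positive on $\R\PP^3\setminus\{o\}$ and vanish at $o$ with positive definite Hessian in an affine chart. This set is convex.

\subsection{Main construction -- Part I. A hyperbolic surface with a single real point}

\begin{proposition}\label{prop:hyp}\textbf{The singular model.}
There is a form $\Phi\in\mathcal P$ such that the surface $\{\Phi=0\}$ contains no entire curve.
\end{proposition}

We adapt to the real setting Duval's construction of a hyperbolic sextic \cite{Du1}, which builds on the deformation method of Shiffman and Zaidenberg \cite{SZ}. Besides Brody's lemma and Picard's theorem we use two classical facts (see \cite{Kob}):
\begin{enumerate}
\item (Borel) An entire curve in a projective plane which omits four lines in general position lies in a diagonal of the quadrilateral they form;
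\item (Hurwitz) If $f_n\to f$ locally uniformly and $f$ does not lie in a hypersurface $D$, then every point where $f$ meets $D$ is a limit of points where $f_n$ meets $D$.
\end{enumerate}

\begin{proof}
Choose linear forms $p_1,\dots,p_m$, any four of them independent, such that $p_{2i}$ is conjugate to $p_{2i-1}$. The planes $\Pi_i=\{p_i=0\}$ meet along double lines $D_{ij}$ and at triple points. Each plane contains $m-1\ge5$ double lines in general position, and each double line contains $m-2\ge4$ triple points. The real form $p_1\cdots p_m$ is non--negative, its real zeros lie on the real lines $D_{2i-1,2i}$, and no triple point is real.

Let $s$ be a real form of degree $m$ which vanishes at no triple point, and let $\mathcal D$ be a set of double lines. Denote by $Z(s,\mathcal D)$ the finite set of zeros of $s$ on the lines of $\mathcal D$. We call the pair $(s,\mathcal D)$ good if every entire curve lying in one of the planes $\Pi_i$ meets the union of the double lines at a point outside $Z(s,\mathcal D)$.

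\emph{Step 1: the first line.} Let $E\subset D_{12}$ be the finite set where $D_{12}$ meets the other lines joining two triple points. We may assume that $o$ is a real point of $D_{12}\setminus E$. Choose $s$, vanishing at no triple point, whose restriction to $D_{12}$ has no zero in $E$, has a zero of order two at $o$, and is positive at the other real points.

The pair $(s,\{D_{12}\})$ is good. Indeed, an entire curve in $\Pi_i$ violating the definition omits four double lines different from $D_{12}$. It therefore lies in a diagonal, and omits the two vertices on it. The diagonal meets a fifth double line at a third point, which is not in $Z(s,\{D_{12}\})$ by the choice of $E$. This contradicts Picard's theorem.

\emph{Step 2: adding a line and its conjugate.} Let $(s,\mathcal D)$ be good, with $\mathcal D$ invariant under conjugation, and let $D=D_{ij}\notin\mathcal D$. Let $M$ be a monomial of degree $m$ in the forms $p_k$, $k\ne i,j$, containing each of them. If $D\neq\overline D$, set $b=M+\overline M$. If $D=\overline D$, take for $M$ a product of factors $p_{2k-1}p_{2k}$ and set $b=M$. In both cases $b$ is real, it vanishes on all double lines other than $D$ and $\overline D$, and its zeros on these two lines are triple points. In particular $s+\lambda b$ agrees with $s$ on the other double lines and at all triple points.

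We claim that $(s+\lambda b,\ \mathcal D\cup\{D,\overline D\})$ is good for large $\lambda>0$. If not, there are $\lambda_n\to\infty$ and entire curves $f_n$ violating the definition. We may assume that they lie in the same plane $\Pi$ and converge to an entire curve $f$. The plane $\Pi$ contains at most one line of the set $\{D,\overline D\}$; we call its other double lines old. By Hurwitz's theorem, $f$ meets each old line which does not contain it only at points of $Z(s,\mathcal D)$.

If $f$ were contained in a double line, it would therefore omit at least $m-3\ge3$ triple points on it, which is impossible. So $f$ lies in no double line, and it omits all triple points. If $\Pi$ contains $D$ or $\overline D$, then $f$ can meet this line only at limits of zeros of $s+\lambda_nb$. These limits are triple points, so $f$ omits the line. This contradicts the goodness of $(s,\mathcal D)$ and proves the claim.

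If $D$ is real, then $b>0$ on its real points, and so is $s+\lambda b$ for large $\lambda$. After finitely many steps we reach a good pair $(s,\mathcal D)$ in which $\mathcal D$ is the set of all double lines. The form $s$ has not changed on $D_{12}$, and it is positive at all real zeros of $p_1\cdots p_m$ other than $o$.

\emph{Step 3: the real point.} The differential of $s$ at $o$ vanishes along $D_{12}$. Let $l$ be a real linear form with $l(o)\ne0$. We add to $s$ the form $(\zeta p_1+\bar\zeta p_2)\,l\,p_3\cdots p_m$, which vanishes on all double lines, and we choose $\zeta\in\C$ so that $s$ becomes singular at $o$. Set
\[
\Phi_\lambda=p_1\cdots p_m+\lambda s .
\]
The Hessian of the first term at $o$ is semidefinite, its kernel is tangent to $D_{12}$, and on this kernel the Hessian of $s$ is positive. So for some $\lambda_0>0$ the form $\Phi_{\lambda_0}$ has positive definite Hessian at $o$, and it is positive on a punctured real neighborhood of $o$. By convexity the same holds, on the same neighborhood, for $0<\lambda\le\lambda_0$. On the rest of $\R\PP^3$ we have $\Phi_\lambda>0$ for small $\lambda>0$, by compactness. Thus $\Phi_\lambda\in\mathcal P$.

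\emph{Step 4: absence of entire curves.} Suppose that $\{\Phi_{\lambda_n}=0\}$ contains an entire curve $f_n$ for a sequence of positive $\lambda_n\to0$. We may assume that $f_n$ converges to an entire curve $f$, which lies in one of the planes. Each $f_n$ meets the planes only at zeros of $s$. By Hurwitz's theorem, $f$ meets the planes which do not contain it only at zeros of $s$. If $f$ lies in a double line, it omits at least four triple points. Otherwise it contradicts the goodness of $(s,\mathcal D)$. Hence $\Phi=\Phi_\lambda$ has the required properties for small $\lambda>0$.
\end{proof}

\subsection{Main construction -- Part II. The surface without $M$--curves}

Choose real coordinates $(x:y:z:w)$ with $o=(0:0:0:1)$. If $\Psi\in\mathcal P$ and $\lambda>0$ is small, then $\Psi-\lambda w^m$ has no real singular zero, and its real zero set is a sphere which shrinks to $o$ as $\lambda\to0$. This holds uniformly for $\Psi$ in a compact subset of $\mathcal P$, because such forms are strictly convex on a fixed ball around $o$ and bounded away from zero outside it.

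\begin{proof}[Proof of Theorem \ref{theo:space}, Item (\ref{it:none})]
Let $\Phi$ be as in Proposition \ref{prop:hyp}, and let $W,V,c$ be given by Theorem \ref{theo:small} for $Y=\{\Phi=0\}$. Take $\lambda>0$ small, and let $X$ be a smooth real surface whose equation is sufficiently close to $\Phi-\lambda w^m$. Then $X$ lies in the interior of $W$, and $\R X$ is a sphere contained in $V$. These conditions are open, and Theorem \ref{theo:small} applies to every real morphism $C\to X$.
\end{proof}

\subsection{Main construction -- Part III. Deformation to a surface with an $M$--curve}

We call two real forms of degree $m$ equivalent if they are joined by a path of real forms without real singular zeros. A singularity at a given pair of conjugate non--real points imposes $8$ independent real conditions, and such pairs depend on $6$ parameters. So the forms with a non--real singular zero have codimension at least two. Consequently, smooth surfaces with equivalent equations are rigidly isotopic.

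\begin{proof}[Proof of Theorem \ref{theo:space}, Item (\ref{it:some})]
We work in the chart $w=1$. Hilbert's construction \cite{Hil}, which starts from two ellipses, gives a smooth plane $M$--curve $\{h(x,y)=0\}$ of degree $m$ without real points at infinity. We may assume that the leading form $h_m$ is positive definite. Set
\[
\Psi_t=t^mh(x/t,y/t)+z^m-z,\qquad \Psi_0=h_m(x,y)+z^m-z .
\]

Let $q(x,y)$ be any convex combination of $h_m$ and of $q_1=x^m+y^m+x^2+y^2$. Then $xq_x+yq_y>0$ outside the origin. So $q+z^m-z$ has a single real critical point $(0,0,z_0)$, with $mz_0^{m-1}=1$, and its value there is negative. It has no real zero at infinity. It follows that $\Psi_0$, and with it $\Psi_t$ for small $t$, is equivalent to $q_1+z^m-z$.

The critical point of the latter polynomial is a non--degenerate minimum. Translating it to $o$ and adding a constant, we see that $\Psi_t$ is equivalent to $\Phi'-\lambda w^m$ for a form $\Phi'\in\mathcal P$ and every $\lambda>0$. The segment from $\Phi'$ to $\Phi$ is a compact subset of $\mathcal P$. So, if $\lambda$ was taken small enough in the construction of $X$, then $\Psi_t$ is equivalent to $\Phi-\lambda w^m$, and hence to the equation of $X$.

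Fix a small $t>0$, and let $X'$ be a smooth real surface whose equation is close to $\Psi_t$. It is rigidly isotopic to $X$. Its section by the plane $z=0$ is close to $\{h(x/t,y/t)=0\}$, so it is a smooth $M$--curve. Since $\R X'$ is a sphere, the real part of $\mathcal O(1)$ is orientable, and Theorem \ref{theo:limit} gives $\delta(X',\mathcal O(1))=0$.
\end{proof}

\begin{remark}\textbf{The obstruction is not symplectic.}
Symplectic parallel transport along a rigid isotopy preserves the Fubini--Study form and commutes with conjugation. It carries the $M$--curve of $X'$ to an invariant symplectic surface in $X$. Thus $X$ contains a symplectic $M$--curve in the hyperplane class, although it contains no algebraic one in any class.
\end{remark}

\end{document}
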